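\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\SL}{\mathrm{SL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
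\numberwithin{equation}{section}

\begin{document}

\title{Poincar\'e duality for local periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a connected reductive subgroup of a reductive $p$-adic group $G$, and let $V$ be any admissible representation of $G$. We prove a Poincar\'e--Lefschetz duality between the $H$-homology of $V$ and that of its contragredient $V^\vee$, in which the boundary is made of Jacquet modules of $V$. No temperedness, unitarity or convergence is assumed. It expresses $\Ext^i_H(V,\BC)$, for $i\geq 2$, in terms of proper Levi subgroups. When multiplicities are finite, for instance for all symmetric pairs, it gives an explicit canonical pairing between $\Hom_H(V,\BC)$ and $\Hom_H(V^\vee,\BC)$, whose radical consists of closed intertwining periods and their higher analogues. We deduce a sharp vanishing theorem in terms of exponents, and the equality of the multiplicities of $V$ and $V^\vee$ when no exponent is resonant. For unimodular pairs this applies to the Aubert duals of all square-integrable representations.
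\end{abstract}

\maketitle

Fix a connected reductive group $G$ over a $p$-adic field and a connected reductive subgroup $H$, the main example being the neutral component of the fixed points of an involution $\theta$. A \emph{local period} of an admissible representation $V$ of $G$ is an element of $\Hom_H(V,\BC)$. There are two general ways to produce one. The first is to integrate matrix coefficients over $H$. By a theorem of Zhang \cite{Zh}, this gives all periods when $V$ is square-integrable and $(G,H)$ is a tempered symmetric pair. The second is to take a period on a Levi subgroup and integrate it along an $H$-orbit in a flag variety, which gives the intertwining periods of \cite{MOY}. Lu and Matringe \cite{LM} ask when the second construction is complete, and conjecture that it is for unimodular pairs and representations induced from square-integrable ones. Both statements concern tempered representations and special pairs. Behind them lies a question which makes sense for every $V$ and every $H$: which periods come from proper Levi subgroups, and what structure do the others have?

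We answer it, for the periods which come from closed orbits, by a duality theorem shaped like that of a manifold with boundary. The boundary is a complex $\partial V$ built from the Jacquet modules of $V$ along the parabolic subgroups defined by cocharacters of $H$; for a symmetric pair these are the $\theta$-stable ones. Write $\Ext^i_\partial(V)$ for $\Ext^i_H(\partial V,\BC)$, and assume that $H$ meets the center of $G$ in a compact group. We prove that
\[\Ext^i_H(V,\BC)\simeq \Ext^i_\partial(V)\qquad (i\geq 2)\]
for every admissible $V$. When multiplicities are finite, we also obtain an exact sequence
\begin{multline*}
0\to \Ext^1_H(V^\vee,\BC)^*\to \Ext^0_\partial(V)\to \Hom_H(V,\BC)\\
\to \Hom_H(V^\vee,\BC)^*\to \Ext^1_\partial(V)\to \Ext^1_H(V,\BC)\to 0,
\end{multline*}
whose middle arrow is given by an explicit finite sum. Thus, modulo the periods which come from the boundary, the periods of $V$ and those of $V^\vee$ are always in perfect duality. The boundary terms vanish unless an exponent of $V$ is \emph{equal} to a modulus character of $H$. So the inequalities on exponents which make integrals converge can be replaced by the exclusion of finitely many values.

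The groups $\Ext^i_H(V,\BC)$ were brought into the subject by Prasad \cite{Pr1,Pr2}, and Aizenbud and Sayag \cite{AS} proved that they are finite dimensional for symmetric pairs. Vanishing theorems are due to Chan and Savin \cite{CS} for generic representations of general linear groups, and to Chen \cite{Ch} for tempered representations of Gan--Gross--Prasad pairs. Cai and Fan \cite{CF} relate these groups to relative cuspidality, and Yang \cite{Ya} computes them in examples with the geometric lemma.

The closest earlier result is the duality theorem of Bernstein and of Schneider and Stuhler \cite{SS} (see also \cite{Be,BBK,NP}), which contains the case $H=G$ of ours. From \cite{SS} and \cite{Be} we take the idea of attaching a coefficient system and a sheaf on a building to a representation, and of finding the Jacquet modules at infinity in the compactification of \cite{BS}. The use of monotonicity along geodesics, and of alternating sums of projectors, follows \cite{SS,MS,BKV}. We work on the building of $H$ with compact open subgroups of $G$. Since $V$ is in general neither admissible nor finitely generated over $H$, no single level is enough, and the duality is obtained as a limit of compatible finite dimensional ones.

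We do not prove the conjecture of \cite{LM} itself, and we say nothing about Archimedean fields. The theorem leaves one number undetermined in the resonant case, namely the rank of the middle arrow.

Section \ref{sec prelim} introduces the Jacquet complex and level structures, and Section \ref{sec desc} states the results. Section \ref{sec sheaves} compares two sheaves, one on the affine and one on the vectorial building of $H$. Section \ref{sec proof} proves the duality theorem, Section \ref{sec pairing} computes the pairing on periods, and Section \ref{sec res} proves the vanishing theorem. Section \ref{sec ex} treats unimodular pairs, the group case, and the rank one Galois pair studied in \cite{LM}.

\tableofcontents

\section{Reductive pairs, Jacquet complexes and level structures}\label{sec prelim}

Let $F$ be a finite extension of $\mathbb{Q}_p$. We use the same letter for an algebraic $F$-group and for its $F$-points. Throughout, $H\subseteq G$ are connected and reductive, a Haar measure on $H$ is fixed, and we assume that \emph{the intersection of $H$ with the center of $G$ is compact}. One can always reach this situation by dividing by the largest split central torus of $G$ contained in $H$, for the representations on which it acts trivially.

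Representations are smooth and complex. For a bounded complex $X$ of representations of $H$, let $\bH^i(X)$ be the $i$-th cohomology group of the $H$-coinvariants of a projective resolution of $X$. This functor commutes with increasing unions, and
\[\Ext^i_H(X,\BC)=\bH^{-i}(X)^*.\]
For a single representation, $\bH^{-i}(V)$ is the homology group $H_i(H,V)$, and $\bH^0(V)=V_H$.

\subsection{The Jacquet complex}

Let $S$ be a maximal split torus of $H$, let $\fa=X_*(S)\otimes\BR$, and let $\fa^+$ be a closed Weyl chamber for $H$. The kernels of the nonzero weights of $S$ on $\mathrm{Lie}(G)$ cut $\fa$ into finitely many relatively open \emph{cones}, which we orient arbitrarily. The chamber $\fa^+$ is a union of cones, and $\{0\}$ is a cone by our assumption on the center.

A cone $\fc$ defines a parabolic subgroup $P_\fc=M_\fc N_\fc$ of $G$, where $\mathrm{Lie}(N_\fc)$ is the sum of the weight spaces which are positive on $\fc$. We also write $P_\lambda$ and $N_\lambda$ for $\lambda\in\fc$. The group $Q_\fc=P_\fc\cap H$ is parabolic in $H$, with Levi component $L_\fc=M_\fc\cap H$ and modulus character
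\[\delta_\fc(q)=|\det(\mathrm{Ad}(q)_{|\mathrm{Lie}(N_\fc\cap H)})|_F.\]
The cocharacters lying in $\fc$ generate a subtorus $S_\fc$ of $S$, which is central in $M_\fc$.

Let $V$ be a representation of $G$ and $j_\fc:V\to V_{N_\fc}$ the projection. Jacquet modules and induction are \emph{not normalized}. If $\fc'$ is a face of $\fc$, then $N_{\fc'}\subseteq N_\fc$ and $Q_\fc\subseteq Q_{\fc'}$, so there is a natural map $\Ind_{Q_{\fc'}}^H(V_{N_{\fc'}})\to \Ind_{Q_\fc}^H(V_{N_\fc})$.

\begin{df}
The \emph{Jacquet complex} of $V$ is the complex of representations of $H$ with terms
\[\CK^k(V)=\bigoplus_{\fc\subseteq\fa^+,\ \dim\fc=k}\Ind_{Q_\fc}^H(V_{N_\fc}),\]
whose differential is the sum of the natural maps multiplied by the incidence numbers of the cones. Thus $\CK^0(V)=V$. The \emph{boundary} of $V$ is the complex $\partial V=[\CK^1(V)\to\CK^2(V)\to\cdots]$, with $\CK^1(V)$ in degree $0$. We set $\Ext^i_\partial(V)=\Ext^i_H(\partial V,\BC)$ for $i\in\BZ$.
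\end{df}

By construction there is a distinguished triangle
\begin{equation}\label{eq triangle}\CK(V)\to V\to\partial V\to \CK(V)[1].\end{equation}
Second adjointness for $H$ gives
\begin{equation}\label{eq shapiro}\Ext^j_H(\Ind_{Q_\fc}^H(V_{N_\fc}),\BC)\simeq \Ext^j_{L_\fc}(V_{N_\fc},\delta_\fc).\end{equation}
Hence the boundary groups are built from the smaller pairs $(M_\fc,L_\fc)$, through a spectral sequence
\begin{equation}\label{eq ss}
\bigoplus_{\fc\subseteq\fa^+,\ \dim\fc=k}\Ext^j_{L_\fc}(V_{N_\fc},\delta_\fc)\ \Longrightarrow\ \Ext_\partial^{j-k+1}(V)\qquad(k\geq1).
\end{equation}

For $\fc\neq\{0\}$ and $\mu\in\Hom_{L_\fc}(V_{N_\fc},\delta_\fc)$, put
\begin{equation}\label{eq closed}J_{\fc,\mu}(v)=\int_{Q_\fc\backslash H}\mu(j_\fc(hv))\,dh.\end{equation}
This is the intertwining period of the closed double coset $P_\fc H$, pulled back along $V\to\Ind_{P_\fc}^G(V_{N_\fc})$. We call it a \emph{closed intertwining period} of $V$. Through \eqref{eq shapiro}, the transpose of $V\to\CK^1(V)$ is $(\mu_\fc)\mapsto\sum\pm J_{\fc,\mu_\fc}$. By integration in stages, the transposes of the other differentials are signed sums of closed intertwining periods for the pairs $(M_{\fc'},L_{\fc'})$, and every $J_{\fc,\mu}$ is also attached to a cone of dimension one.

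\subsection{The two buildings of $H$}\label{sec buildings}

Let $Y$ be the extended Bruhat--Tits building of $H$ \cite{BT}. It is a locally compact CAT(0) space on which $H$ acts properly and cocompactly. The apartment $\CA$ of $S$ is an affine space under $\fa$, normalized so that $Q_\lambda$ fixes the end of the rays $x+\BR_{\geq0}\lambda$. Let $\Delta$ be the vectorial building, that is, the topological quotient of $H\times\fa^+$ by $(hq,\lambda)\sim(h,\lambda)$ for $q\in Q_\lambda$. Let $\Sigma$ be its unit sphere, which is compact. We use the following standard facts (see \cite{BS}, \cite[II.8]{BH} and \cite{Co}).
\begin{itemize}
\item If $Q_0$ is the minimal parabolic subgroup attached to $\fa^+$, then $Y=Q_0\CA$.
\item The addition $\CA\times\fa^+\to\CA$ extends to a continuous $H$-equivariant map $Y\times\Delta\to Y$, $(x,\xi)\mapsto x+\xi$. The path $t\mapsto x+t\xi$ is a geodesic of speed $|\xi|$, and $x+\Delta=Y$.
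\item The end of this ray depends only on $\xi$, and this identifies $\Sigma$ homeomorphically with the visual boundary of $Y$.
\end{itemize}
For $\xi=h\lambda\in\Delta$ we put $N_\xi=hN_\lambda h^{-1}$, and we let $j_\xi:V\to V_{N_\xi}$ be the projection.

Consider a locally finite $N_H(S)$-stable family of affine hyperplanes of $\CA$ with rational directions, which contains the walls and has bounded facets. The $H$-translates of its facets partition $Y$, because any $h\in H$ agrees on $\CA\cap h^{-1}\CA$ with an element of $N_H(S)$. We call such a partition a \emph{cell structure}. It makes $Y$ a locally finite polyhedral complex with finitely many orbits of cells. The stabilizer $H_\tau$ of a cell $\tau$ is compact and open, and acts on its orientation line $\ori_\tau$.

The translations in $N_H(S)$ form a lattice commensurable with $X_*(S)$, so the orbit of a hyperplane with rational direction is locally finite. Hence any cell structure can be refined so that finitely many given affine subspaces with rational directions become unions of cells. Any two cell structures have a common refinement.

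\subsection{Level structures}

\begin{df}\label{df level}
A \emph{level structure} is a family $U=(U_y)_{y\in Y}$ of compact open subgroups of $G$ with the following properties.
\begin{enumerate}
\item[(U1)] $U_{hy}=hU_yh^{-1}$ for $h\in H$.
\item[(U2)] For some cell structure, said to be \emph{adapted} to $U$, the group $U_y=U_\tau$ depends only on the cell $\tau$ of $y$, and $U_{\tau'}\subseteq U_\tau$ when $\tau'\subseteq\overline\tau$.
\item[(U3)] For $y\in\CA$ and $\lambda\in\fa$ one has $U_y=(U_y\cap N_\lambda)(U_y\cap P_{-\lambda})$. As $t$ grows, $U_{y+t\lambda}\cap P_{-\lambda}$ decreases, while $U_{y+t\lambda}\cap N_\lambda$ increases and exhausts $N_\lambda$.
\end{enumerate}
We write $U'\subseteq U$ if $U'_y\subseteq U_y$ for all $y$. We denote by $e_y$, or $e_\tau$, the projector onto the $U_y$-fixed vectors in any representation of $G$.
\end{df}

\begin{lem}\label{lm existence}
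There is a decreasing sequence $(U^n)$ of level structures, with a common adapted cell structure, such that $(U^n_y)_n$ is a basis of neighborhoods of the identity for each $y$. Every level structure contains some $U^n$.
\end{lem}

\begin{proof}
By Landvogt's theorem \cite[Theorem 2.2.1]{La}, there is an $H$-equivariant map $\iota$ from $Y$ to the extended building of $G$ which sends $\CA$ affinely into the apartment of a maximal split torus $T\supseteq S$. Equivariance under $S$ forces its linear part to be the inclusion of $\fa$ in $X_*(T)\otimes\BR$. For $r>0$, let $U_y$ be the Moy--Prasad group $G_{\iota(y),r+}$ \cite{MP}. Then (U1) holds.

Let $z$ lie in the apartment of $T$, and choose any system of positive roots. The group $G_{z,r+}$ is the product of its intersections with the positive nondivisible root groups (in any order), with $Z_G(T)$, and with the negative root groups. The middle factor does not depend on $z$. The factor attached to a root $\alpha$ is a nondecreasing, left continuous step function of $\alpha(z)$, which exhausts the root group. This gives (U3).

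The jumps of these step functions form periodic discrete sets, which do not change when $r$ is increased by a suitable $r_0>0$. Pulling the corresponding hyperplanes back to $\CA$, we get one cell structure which satisfies (U2) for all $r=nr_0$. This defines $U^n$. For the last assertion, note that a common adapted cell structure has finitely many orbits of cells.
\end{proof}

\section{Description of the results}\label{sec desc}

From now on $V$ is an admissible representation of $G$.

\begin{thm}[Duality]\label{thm duality}
For every $i\in\BZ$ there is a bilinear pairing
\[\bH^i(\CK(V))\times H_i(H,V^\vee)\to\BC,\]
functorial in $V$, which is nondegenerate in each variable.
\end{thm}

For $\ell'\in\Hom_H(V^\vee,\BC)$, let $e_\tau\ell'\in V^{U_\tau}$ be the vector which represents $\ell'\circ e_\tau$. In the same way, $\ell\in\Hom_H(V,\BC)$ gives $e_\tau\ell\in(V^\vee)^{U_\tau}$. We call $U$ \emph{small} if the images of the spaces $(V^\vee)^{U_y}$ span $(V^\vee)_H$. If $\Hom_H(V^\vee,\BC)$ is finite dimensional, then $U^n$ is small for large $n$.

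\begin{thm}\label{thm sequence}
\begin{enumerate}
\item The natural map $\Ext^i_\partial(V)\to\Ext^i_H(V,\BC)$ is bijective for $i\geq2$ and surjective for $i=1$.
\item Suppose that all the spaces $\Ext^i_H(V^\vee,\BC)$ are finite dimensional. Then $\Ext^i_H(V^\vee,\BC)^*\simeq\Ext_\partial^{1-i}(V)$ for $i\geq 2$, and there is an exact sequence
\begin{multline}\label{eq six}
0\to \Ext^1_H(V^\vee,\BC)^*\to \Ext^0_\partial(V)\to \Hom_H(V,\BC)\\
\to \Hom_H(V^\vee,\BC)^*\to \Ext^1_\partial(V)\to \Ext^1_H(V,\BC)\to 0.
\end{multline}
\item The middle arrow of \eqref{eq six} is $\ell\mapsto\{\ell,\cdot\}$, where
\begin{equation}\label{eq pairing}
\{\ell,\ell'\}=\sum_{\tau}\frac{(-1)^{\dim\tau}}{\vol(H_\tau)}\,\langle e_\tau\ell',e_\tau\ell\rangle.
\end{equation}
Here $U$ is any small level structure, and $\tau$ runs over representatives of the $H$-orbits of cells of any adapted cell structure. The sum does not depend on these choices.
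\end{enumerate}
\end{thm}

We call \eqref{eq pairing} the \emph{canonical pairing}. The hypothesis in (2) holds whenever $(G,H)$ is a symmetric pair and $V$ has finite length: Delorme \cite{De} proved finiteness in degree $0$, and Aizenbud and Sayag \cite{AS} deduced it in all degrees.

By \eqref{eq ss} and \eqref{eq six}, the radical of the canonical pairing in $\Hom_H(V,\BC)$ has a filtration whose first step is the span of the closed intertwining periods. The further steps are subquotients of $\bigoplus_{\dim\fc=k}\Ext^{k-1}_{L_\fc}(V_{N_\fc},\delta_\fc)$, for $k\geq2$. The following invariant controls all these terms.

\begin{df}
Let $V$ have finite length. We say that $V$ is \emph{resonant} along a cone $\fc\neq\{0\}$ if the restriction of $\delta_\fc$ to $S_\fc$ is an eigencharacter of $S_\fc$ on $V_{N_\fc}$. The \emph{resonance rank} $\rho(V)$ is the largest dimension of such a cone, and is $0$ if there is none.
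\end{df}

\begin{thm}\label{thm resonance}
Let $V$ have finite length, and put $\rho=\rho(V)$.
\begin{enumerate}
\item One has $\rho(V^\vee)=\rho$, and $\Ext^i_H(V,\BC)=0$ for $i>\rho$.
\item If $\rho\geq1$ and $\Ext^\rho_H(V^\vee,\BC)$ is finite dimensional, then its dual is the kernel of the closed intertwining period map
\[\bigoplus_{\fc\subseteq\fa^+,\ \dim\fc=\rho}\Hom_{L_\fc}(V_{N_\fc},\delta_\fc)\to\bigoplus_{\fc\subseteq\fa^+,\ \dim\fc=\rho-1}\Hom_{L_\fc}(V_{N_\fc},\delta_\fc).\]
\item If $\rho\leq1$ and the hypothesis of Theorem \ref{thm sequence}(2) holds, then the radical of the canonical pairing is exactly the span of the closed intertwining periods.
\item If $\rho=0$, there is a nondegenerate pairing between $V_H$ and $(V^\vee)_H$. So $V$ is distinguished if and only if $V^\vee$ is. If one of the two multiplicities is finite, then the canonical pairing is perfect, and for $U$ small, with $\tau$ as in \eqref{eq pairing},
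\begin{equation}\label{eq mult}
\dim\Hom_H(V,\BC)=\dim\Hom_H(V^\vee,\BC)=\sum_\tau(-1)^{\dim\tau}\dim(V^{U_\tau}\otimes\ori_\tau)^{H_\tau}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}\label{rem branching}
General branching problems are included. If $\pi$ and $\pi'$ are admissible representations of $G$ and $H$, then $\Ext^i_H(\pi,\pi')=\Ext^i_H(\pi\otimes\pi'^\vee,\BC)$, and the theorems apply to the pair $(G\times H,H)$. In particular one can twist by any character of $H$.
\end{rem}

\begin{rem}\label{rem disconnected}
Let $H'\subseteq G$ contain $H$ as a normal subgroup of finite index, for instance $H'=G^\theta$. Then $\Ext^i_{H'}(V,\BC)=\Ext^i_H(V,\BC)^{H'/H}$. Conjugation by $H'$ preserves the Haar measure and transports level structures to level structures, so the canonical pairing is $H'$-invariant by Theorem \ref{thm sequence}(3). Hence the vanishing in Theorem \ref{thm resonance}(1), and the perfectness in Theorem \ref{thm resonance}(4), also hold for $H'$.
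\end{rem}

\section{Basic properties of the sheaves attached to a level structure}\label{sec sheaves}

In this section $U$ is a fixed level structure.

\subsection{Monotonicity along rays}

\begin{lem}\label{lm rays}
Let $x\in Y$, $v\in V^{U_x}$ and $\xi\in\Delta$, and put $y_t=x+t\xi$ for $t\geq0$. Then $e_{y_t}v$ is the average of $v$ over $U_{y_t}\cap N_\xi$. Consequently:
\begin{enumerate}
\item if $e_{y_t}v=0$, then $e_{y_s}v=0$ for all $s\geq t$;
\item $j_\xi v=0$ if and only if $e_{y_t}v=0$ for some $t$.
\end{enumerate}
\end{lem}

\begin{proof}
By (U1) we may assume that $x\in\CA$ and $\xi\in\fa^+$. By (U3), $e_{y_t}$ is the average over $U_{y_t}\cap P_{-\xi}$ followed by the average over $U_{y_t}\cap N_\xi$. The first group lies in $U_x$, so it fixes $v$. The second increases with $t$, which gives (1). It also exhausts $N_\xi$. Since $j_\xi v=0$ exactly when the average of $v$ over some compact open subgroup of $N_\xi$ vanishes, this gives (2).
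\end{proof}

Let $Z$ be a locally compact space, $W$ a vector space, and $(W_z)_{z\in Z}$ a family of subspaces such that $\{z:w\in W_z\}$ is open for each $w\in W$. The locally constant functions $f$ with $f(z)\in W_z$ form a subsheaf of the constant sheaf $W$. We call the quotient, whose stalks are the $W/W_z$, the \emph{sheaf with kernels $W_z$}. Let $\CF$ and $\CF'$ be two such sheaves, on $Z$ and $Z'$, and let $f:Z'\to Z$ be continuous with $W_{f(z')}\subseteq W'_{z'}$ for all $z'$. Then the identity of $W$ induces a morphism $f^*\CF\to\CF'$.

For a subspace $W$ of $V$ we define:
\begin{itemize}
\item the sheaf $\CF^U(W)$ on $Y$, with kernels $W\cap\ker e_y$ and stalks $e_yW$;
\item the sheaf $\CJ(W)$ on $\Delta$, with kernels $W\cap\ker j_\xi$ and stalks $j_\xi W$.
\end{itemize}
The openness condition holds on $Y$ because $U_y\subseteq U_{y'}$ for $y'$ near $y$, by (U2). To check it on $\Delta$, fix $x$ and apply Lemma \ref{lm rays}(2) to a level structure whose group at $x$ fixes $w$. The set $\{\xi:j_\xi w=0\}$ is then the union over $t$ of the open sets $\{\xi:e_{x+t\xi}w=0\}$.

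\subsection{Comparison of the two sheaves}

\begin{lem}\label{lm contraction}
Let $\CF$ be the sheaf on $Z$ with kernels $W_z$. Let $\eta:[0,1]\times Z\to Z$ be a homotopy from a constant map $z_0$ to the identity. Suppose that $W_{z_0}=0$ and that $W_{\eta(t,z)}\subseteq W_z$ for all $t$ and $z$. Then $H^0(Z,\CF)=W$, and $H^i(Z,\CF)=0$ for $i>0$.
\end{lem}

\begin{proof}
Let $p:[0,1]\times Z\to Z$ be the projection. The morphism $\eta^*\CF\to p^*\CF$ gives a map $H^*(Z,\CF)\to H^*([0,1]\times Z,p^*\CF)$. The restrictions of the target to $t=0$ and to $t=1$ coincide, since both are inverse to the isomorphism $p^*$ \cite[Section 2.7]{KS}. At $t=1$ we obtain the identity of $H^*(Z,\CF)$. At $t=0$ we obtain the composite $H^*(Z,\CF)\to\CF_{z_0}=W\to H^*(Z,\CF)$. The composite in the other order is the identity of $W$.
\end{proof}

\begin{prop}\label{prop comparison}
Let $x\in Y$ and $W\subseteq V^{U_x}$.
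\begin{enumerate}
\item $H^0(Y,\CF^U(W))=W$, and $H^i(Y,\CF^U(W))=0$ for $i>0$.
\item The proper map $\exp_x:\Delta\to Y$, $\xi\mapsto x+\xi$, induces an isomorphism
\[H^*_c(Y,\CF^U(W))\simeq H^*_c(\Delta,\CJ(W)).\]
\end{enumerate}
\end{prop}

\begin{proof}
The morphism $\exp_x^*\CF^U(W)\to\CJ(W)$ exists by Lemma \ref{lm rays}(2). Let $\overline Y=Y\cup\Sigma$ be the visual compactification and $\overline\Delta=\Delta\cup\Sigma$ the radial one. Then $\exp_x$ extends continuously by the identity of $\Sigma$.

Extend both sheaves by taking the kernel $W\cap\ker j_\xi$ at $\xi\in\Sigma$. The openness condition is clear on $\overline\Delta$. On $\overline Y$, suppose that $j_\xi w=0$. Then $e_yw=0$ for all $y$ in a ball around some point $x+t\xi$. By Lemma \ref{lm rays}, $w$ lies in the kernel at every point of $\overline Y$ whose geodesic from $x$ meets this ball. These points form a neighborhood of $\xi$.

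Let $\eta(t,\cdot)$ be the radial retraction onto the closed ball of radius $t/(1-t)$, centered at $x$ in $Y$ and $\overline Y$, and at $0$ in $\overline\Delta$. By Lemma \ref{lm rays}, Lemma \ref{lm contraction} applies to these three spaces. The case of $Y$ is (1). The other two show that $\exp_x$ induces an isomorphism from the cohomology of $\overline Y$ to that of $\overline\Delta$, both being $W$. It induces the identity on the cohomology of $\Sigma$. Now (2) follows from the five lemma, applied to the long exact sequences of $(\overline Y,\Sigma)$ and $(\overline\Delta,\Sigma)$.
\end{proof}

\subsection{Cellular complexes}\label{sec cellular}

Let $Z$ be locally compact, with a finite filtration by closed subsets $Z^k$. Let $\CF$ be a sheaf such that $H^*_c(Z^k\setminus Z^{k-1},\CF)$ is concentrated in degree $k$. The groups
\[C^k_c(Z,\CF)=H^k_c(Z^k\setminus Z^{k-1},\CF),\]
with the connecting maps, form a complex which computes $H^*_c(Z,\CF)$. It is functorial for proper maps which preserve the filtrations. We need three cases.

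(a) For $Y$ with the skeleta of an adapted cell structure, we get the usual complex of finitely supported cochains, with terms $\bigoplus_{\dim\sigma=k}\ori_\sigma^*\otimes e_\sigma W$ and transition maps $e_\sigma$. The cochains with arbitrary support compute $H^*(Y,\CF^U(W))$.

(b) Filter $\Delta$ by the unions of the $H\fc$ with $\fc\subseteq\fa^+$ and $\dim\fc\leq k$. We have $H\fc\simeq H/Q_\fc\times\fc$, and on this set $\CJ(W)$ is pulled back from the compact totally disconnected space $H/Q_\fc$. So the hypothesis holds, and the complex
\[\CK(W):=C^*_c(\Delta,\CJ(W))\]
has terms $\bigoplus_{\dim\fc=k}\Gamma(H/Q_\fc,\CJ(W))$.

For $W=V$ this is the Jacquet complex. Indeed, a section $s$ corresponds to the function $h\mapsto h\,s(h^{-1}Q_\fc)$. The functions obtained in this way are the $Q_\fc$-equivariant ones which are locally of the form $h\mapsto j_\fc(hv)$, that is, the elements of $\Ind_{Q_\fc}^H(V_{N_\fc})$. The differentials agree, as one sees by restricting to the chambers $h\fa^+$. In general $\CK(W)$ is a subcomplex of $\CK(V)$. By compactness of $H/Q_\fc$, the assignment $W\mapsto\CK(W)$ commutes with increasing unions.

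(c) For a cell $\tau$, the space $\overline\tau\times\Delta$, with the product filtration and the pullback of $\CJ(W)$, gives $C^*(\overline\tau)\otimes\CK(W)$. Here $C^*(\overline\tau)$ is the cellular cochain complex of the polytope $\overline\tau$.

\section{Proof of the duality theorem}\label{sec proof}

Proposition \ref{prop comparison} depends on a base point $x$. We make it $H$-equivariant by letting $x$ vary over $Y$.

Fix any cell structure $\CD$ adapted to all the $U^n$. In this section all level structures are adapted to $\CD$, and $\tau$ denotes a cell of $\CD$. Choose a refinement $\CD'$ such that, for all $\tau\subseteq\CA$ and $\fc\subseteq\fa^+$, the affine span of $\tau+\fc$ is a union of cells of $\CD'$. This is possible because these spans have rational directions and are finite in number modulo the translations in $N_H(S)$. Write $Y'$ for $Y$ filtered by the skeleta of $\CD'$. Since $Y=Q_0\CA$, every pair $(\tau,h\fc)$ is $H$-conjugate to one of the above. Hence the proper map
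\begin{equation}\label{eq exp}\overline\tau\times\Delta\to Y',\qquad(x,\xi)\mapsto x+\xi,\end{equation}
preserves the filtrations.

\subsection{A chain of quasi-isomorphisms}

Let $\tau\mapsto X^\tau$ be an $H$-equivariant system of bounded complexes, with transition maps $X^\tau\to X^{\tau'}$ for $\tau'\subseteq\overline\tau$. Its complex of chains is $\Ch(X^\tau)=\bigoplus_\tau\ori_\tau\otimes X^\tau$, where $\ori_\tau$ sits in degree $-\dim\tau$ and
\[d(\tau\otimes\alpha)=\partial\tau\otimes\alpha+(-1)^{\dim\tau}\tau\otimes d\alpha.\]
The functor $\Ch$ preserves quasi-isomorphisms. For a constant system $X$, the augmentation $\Ch(X)\to X$ is a quasi-isomorphism, because $Y$ is contractible.

Let $U'\subseteq U$ be level structures, and put $V^\tau=V^{U_\tau}$. By (U2), $V^\tau\subseteq V^{U_x}\subseteq V^{U'_x}$ for $x\in\overline\tau$. Define complexes of smooth representations of $H$ by
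\begin{align*}
K_U&=\Ch\big(\CK(V^\tau)\big), & R_U&=\Ch\big(C^*(\overline\tau)\otimes\CK(V^\tau)\big),\\
B_{U,U'}&=\Ch\big(C^*_c(Y',\CF^{U'}(V^\tau))\big), & E_U&=C^*_c(Y',\CF^U(V)).
\end{align*}
The transition maps come from the inclusions $V^\tau\subseteq V^{\tau'}$ and from restriction of cochains to $\overline{\tau'}$. There are $H$-equivariant maps
\begin{equation}\label{eq zigzag}
K_U\xrightarrow{\ a\ }R_U\xleftarrow{\ b\ }B_{U,U'}\xrightarrow{\ c\ }E_{U'}.
\end{equation}
The map $a$ is the tensor product with $1\in C^0(\overline\tau)$. The map $b$ is the pullback along \eqref{eq exp}; the morphism of sheaves which it requires exists by Lemma \ref{lm rays}(2) for $U'$. The map $c$ is the augmentation given by the inclusions $V^\tau\subseteq V$.

\begin{lem}\label{lm zigzag}
The maps $a$ and $b$ are quasi-isomorphisms. If $U'=U$, so is $c$.
\end{lem}

\begin{proof}
For $a$ this holds because $\overline\tau$ is contractible. For $b$, fix $\tau$ and a vertex $x$ of $\tau$. Restriction to $\{x\}\times\Delta$ is a quasi-isomorphism $C^*(\overline\tau)\otimes\CK(V^\tau)\to\CK(V^\tau)$. Its composite with the pullback along \eqref{eq exp} is a quasi-isomorphism by Proposition \ref{prop comparison}(2), applied to $U'$ and $W=V^\tau$. So $b$ is a quasi-isomorphism cell by cell.

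Let $U'=U$, and filter both sides of $c$ by the cochain degree on $Y'$. We are reduced to showing that, for each $y\in Y$, the augmentation
\[\Ch(e_yV^\tau)\to V^{U_y}\]
is a quasi-isomorphism. We check this on linear duals. Put $W=(V^\vee)^{U_y}=(V^{U_y})^*$. The annihilator of $e_yV^\tau$ in $W$ is $W\cap\ker e_\tau$. Hence the dual of $\Ch(e_yV^\tau)$ is the complex of cochains of $\CF^U(W)$ with arbitrary support. Its cohomology is $W$ by Proposition \ref{prop comparison}(1), applied to $V^\vee$ at the point $y$.
\end{proof}

Taking $U'=U$, we obtain isomorphisms
\[\phi_U=c\,b^{-1}a:\bH^i(K_U)\to\bH^i(E_U).\]

\subsection{Duality at a fixed level}

Let $D_U=\bigoplus_{\sigma\in\CD'}\ori_\sigma\otimes(V^\vee)^{U_\sigma}$ be the complex of chains of the system $\sigma\mapsto(V^\vee)^{U_\sigma}$ on $\CD'$. Evaluation of cochains on chains is an $H$-invariant pairing $\langle\ ,\ \rangle$ between $E_U^k$ and $D_U^{-k}$. The differentials are adjoint, because the projectors $e_\sigma$ are adjoint to the inclusions.

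The terms of both complexes are finite sums of representations compactly induced from finite dimensional representations of the groups $H_\sigma$. So they are projective, and $\bH^*$ is computed by taking coinvariants. Put
\[[u,z]=\int_H\langle hu,z\rangle\,dh\qquad(u\in E_U^k,\ z\in D_U^{-k}).\]
The integrand has compact support. On the summands attached to the orbit of $\sigma$, this is the pairing given by integration over $H_\sigma$ between the $H_\sigma$-coinvariants of two dual finite dimensional representations. It is therefore a perfect pairing of the complexes $(E_U)_H$ and $(D_U)_H$. We obtain perfect pairings of finite dimensional spaces
\begin{equation}\label{eq level}
\bH^i(K_U)\times\bH^{-i}(D_U)\to\BC,\qquad [t,z]_U=[\phi_U(t),z].
\end{equation}

\begin{lem}\label{lm compat}
Let $U'\subseteq U$. The inclusions $K_U\subseteq K_{U'}$ and $D_U\subseteq D_{U'}$ preserve the pairings \eqref{eq level}. In particular they induce injections on $\bH^*$.
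\end{lem}

\begin{proof}
The quotient maps $\CF^{U'}(W)\to\CF^U(W)$ give maps $E_{U'}\to E_U$ and $B_{U,U'}\to B_{U,U}$, which we both call $p$. The first is adjoint to the inclusion $D_U\subseteq D_{U'}$.

Let $t\in\bH^i(K_U)$, let $t'$ be its image in $\bH^i(K_{U'})$, and put $s=b^{-1}a(t)\in\bH^i(B_{U,U'})$. The inclusions $K_U\subseteq K_{U'}$, $R_U\subseteq R_{U'}$ and $B_{U,U'}\subseteq B_{U',U'}$ commute with $a$, $b$ and $c$, so $\phi_{U'}(t')=c(s)$. We also have $bp=b$ and $cp=pc$, so $\phi_U(t)=pc(s)$. Thus $\phi_U(t)=p\,\phi_{U'}(t')$, which is the first assertion. The second follows because \eqref{eq level} is perfect.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm duality}]
For each cell $\tau$, the spaces $V^{U^n_\tau}$ exhaust $V$. Hence the union of the $K_{U^n}$ is the complex of chains of the constant system $\CK(V)$. In the same way, the union of the $D_{U^n}$ is that of the constant system $V^\vee$. Therefore
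\[\bH^i(\CK(V))=\varinjlim\bH^i(K_{U^n}),\qquad H_i(H,V^\vee)=\varinjlim\bH^{-i}(D_{U^n}).\]
By Lemma \ref{lm compat}, the pairings \eqref{eq level} define a pairing of the limits. A nonzero element of either limit comes from some level, where it already pairs nontrivially with an element of the other side. All the constructions are functorial in $V$.
\end{proof}

Since any $U$ contains some $U^n$, the proof also shows that
\begin{equation}\label{eq inj}\bH^{-i}(D_U)\to H_i(H,V^\vee)\quad\text{is injective.}\end{equation}

\begin{proof}[Proof of Theorem \ref{thm sequence}(1) and (2)]
The triangle \eqref{eq triangle} gives a long exact sequence
\[\cdots\to\Ext^i_\partial(V)\to\Ext^i_H(V,\BC)\to\bH^{-i}(\CK(V))^*\to\Ext^{i+1}_\partial(V)\to\cdots\]
By Theorem \ref{thm duality}, $\bH^{-i}(\CK(V))=0$ for $i>0$. This gives (1). Under the hypothesis of (2), the same theorem identifies $\bH^{i}(\CK(V))$ with $\Ext^i_H(V^\vee,\BC)$ for all $i$. As $\Ext^i_H(V,\BC)=0$ for $i<0$, this gives (2).
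\end{proof}

\section{The canonical pairing}\label{sec pairing}

We keep the notation of Section \ref{sec proof}. Let $\ell'\in\Hom_H(V^\vee,\BC)$. It restricts to a linear form on $\bH^0(D_U)$, and so by \eqref{eq level} it defines an element $t_U(\ell')\in\bH^0(K_U)$. Put
\[v_U(\ell')=\sum_{\tau\in H\backslash\CD}\frac{(-1)^{\dim\tau}}{\vol(H_\tau)}\,e_\tau\ell'\ \in V_H.\]

\begin{prop}\label{prop formula}
The composite $K_U\to\CK(V)\to V$ sends $t_U(\ell')$ to $v_U(\ell')$.
\end{prop}

\begin{proof}
Define $B^\circ$ and $E^\circ$ like $B_{U,U}$ and $E_U$, but with $\CD$ in place of $\CD'$. The identity of $Y$ sends the skeleta of $\CD$ into those of $\CD'$. So it induces quasi-isomorphisms $B_{U,U}\to B^\circ$ and $E_U\to E^\circ$, which commute with the augmentations. Let $s\in\bH^0(B^\circ)$ be the image of $b^{-1}a(t_U(\ell'))$. We first find a cycle which represents $s$.

The terms of $B^\circ$, $E^\circ$ and $E_U$ are direct sums indexed by cells or pairs of cells, and these have compact open stabilizers. So the terms are projective, and $u\mapsto\int_Hhu\,dh$ embeds their coinvariants in the spaces of $H$-invariant infinite sums. This identifies both $\bH^0(E_U)$ and $\bH^0(E^\circ)$ with $\Gamma(Y,\CF^U(V))^H$. By the definition of \eqref{eq level}, $\phi_U(t_U(\ell'))$ is the section $y\mapsto e_y\ell'$.

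Put $\epsilon_k=(-1)^{k(k+1)/2}$, let $\tau^*$ be the cochain dual to an oriented cell $\tau$, and set
\[z=\sum_{\tau\in H\backslash\CD}\frac{\epsilon_{\dim\tau}}{\vol(H_\tau)}\ \tau\otimes\tau^*\otimes e_\tau\ell'\ \in B^\circ.\]
Its integral over $H$ is $\sum_{\tau\in\CD}\epsilon_{\dim\tau}\,\tau\otimes\tau^*\otimes e_\tau\ell'$. Let $\dim\tau=k$, and let $\tau'$ be a face of codimension one. The coefficient of $\tau'\otimes\tau^*$ in the differential of this sum is
\[[\tau:\tau']\big(\epsilon_k\,e_\tau\ell'+(-1)^{k-1}\epsilon_{k-1}\,e_\tau e_{\tau'}\ell'\big)=0,\]
and no other terms occur. So $z$ is a cycle in the coinvariants of $B^\circ$. Its augmentation is the section $y\mapsto e_y\ell'$. As $B^\circ\to E^\circ$ is a quasi-isomorphism, $z$ represents $s$.

Next define $\tr:\Ch(C^*(\overline\tau)\otimes V)\to V$. It is zero outside degree $0$, and for $\dim\tau=\deg\varphi=k$ it is given by
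\[\tr(\tau\otimes\varphi\otimes v)=(-1)^{k}\epsilon_k\,\varphi(\tau)v.\]
This is a morphism of complexes: if $\deg\varphi=k-1$, then
\[\tr\, d(\tau\otimes\varphi\otimes v)=\big((-1)^{k-1}\epsilon_{k-1}+\epsilon_k\big)\varphi(\partial\tau)v=0.\]
Restriction to $0\in\Delta$, followed by $\tr$, gives a map $r:R_U\to V$, and $ra$ is the composite in the statement.

On $\overline\tau\times\{0\}$ the map \eqref{eq exp} is the inclusion of $\overline\tau$, on which $\CF^U(V^\tau)$ is the constant sheaf $V^\tau$. Hence $rb$ factors through $B^\circ$, by the map which restricts the $\tau$-component to $\overline\tau$ and then applies $\tr$. This map sends $z$ to $v_U(\ell')$, since $\epsilon_k^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sequence}(3)]
Let $U$ be small and adapted to $\CD$. By \eqref{eq inj}, $\bH^0(D_U)=(V^\vee)_H$. So the image of $t_U(\ell')$ in $\bH^0(\CK(V))$ is the element which corresponds to $\ell'$ under Theorem \ref{thm duality}. By Proposition \ref{prop formula}, the middle arrow of \eqref{eq six} sends $\ell$ to $\ell'\mapsto\ell(v_U(\ell'))$. This is \eqref{eq pairing}. In particular all small level structures adapted to $\CD$ give the same sum.

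The sum does not change when the cell structure is refined. Indeed, the cells $\sigma$ which subdivide $\tau$ satisfy $\sum_\sigma(-1)^{\dim\sigma}=(-1)^{\dim\tau}$, and the $H_\tau$-orbit of $\sigma$ has $\vol(H_\tau)/\vol(H_\sigma)$ elements. Finally, $\CD$ can be chosen adapted to any two given level structures.
\end{proof}

\begin{rem}\label{rem integral}
When the matrix coefficients of $V$ are integrable over $H$, the canonical pairing inverts their integration, so it can be seen as a substitute for the construction of \cite{Zh}. More precisely, for $w\in(V^\vee)^{U_x}$ we then have
\[\int_H\langle h\,v_U(\ell'),w\rangle\,dh=\sum_{\tau\in\CD}(-1)^{\dim\tau}\ell'(e_\tau w)=\ell'(w).\]
The first equality is an unfolding, and the sum converges absolutely. For the second, let $m(y)$ be the cell containing the points of $[x,y)$ close to $y$, and let $m(x)$ be the cell of $x$. Then $m(y)$ depends only on the cell of $y$. Moreover $e_yw=e_{m(y)}w$ by (U2), (U3) and Lemma \ref{lm rays}. Each set $m^{-1}(\sigma)\setminus\{x\}$ is fibered in half-open intervals by the rays from $x$, so its Euler characteristic with compact supports is zero. Only the term $\ell'(e_xw)=\ell'(w)$ remains.
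\end{rem}

\section{Resonance and closed intertwining periods}\label{sec res}

\begin{lem}\label{lm nonres}
If $V$ has finite length and is not resonant along $\fc\neq\{0\}$, then $\Ext^j_{L_\fc}(V_{N_\fc},\delta_\fc)=0$ for all $j$.
\end{lem}

\begin{proof}
The $M_\fc$-module $V_{N_\fc}$ has finite length. On each of its irreducible subquotients, $S_\fc$ acts by a character different from $\delta_\fc$. As $S_\fc$ is central in $L_\fc$, all the $\Ext$ groups from such a subquotient to $\delta_\fc$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm resonance}]
By Casselman's theorem \cite[Section 4.2]{Ca}, $(V^\vee)_{N_{-\fc}}$ is the contragredient of $V_{N_\fc}$. Since $\delta_{-\fc}=\delta_\fc^{-1}$ on $L_\fc$, the representation $V$ is resonant along $\fc$ if and only if $V^\vee$ is resonant along $-\fc$. So $\rho(V^\vee)=\rho$.

By Lemma \ref{lm nonres} and \eqref{eq shapiro}, the terms $\CK^k(V)$ with $k>\rho$ have no homology. Hence $\bH^*(\CK(V))$ is also the value of $\bH^*$ on the quotient complex
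\[\CK^0(V)\to\cdots\to\CK^\rho(V).\]
It therefore vanishes in degrees $>\rho$, and in degree $\rho$ it is the cokernel of $\CK^{\rho-1}(V)_H\to\CK^\rho(V)_H$. By Theorem \ref{thm duality}, $\Ext^i_H(V^\vee,\BC)=0$ for $i>\rho$. Exchanging $V$ and $V^\vee$ gives (1). Taking the dual of the cokernel gives (2).

If $\rho\leq1$, then \eqref{eq ss} shows that $\Ext^0_\partial(V)=\Hom_H(\CK^1(V),\BC)$. Its image in $\Hom_H(V,\BC)$ is the span of the forms \eqref{eq closed}. So (3) follows from \eqref{eq six}.

If $\rho=0$, then $\bH^0(\CK(V))=V_H$, and Theorem \ref{thm duality} gives the nondegenerate pairing. Suppose that one multiplicity is finite. Then the two are equal, and Theorem \ref{thm sequence}(2) applies because of (1). All the boundary groups vanish, so the canonical pairing is perfect. For $U$ small, (1) and \eqref{eq inj} show that the complex $(D_U)_H$ has cohomology only in degree $0$, where it is $(V^\vee)_H$. Its Euler characteristic is that of the dual complex $(E_U)_H$. This is the right-hand side of \eqref{eq mult} for the cell structure $\CD'$. It is the same for every adapted cell structure, since subdivision induces a quasi-isomorphism of bounded complexes of projective representations.
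\end{proof}

\begin{rem}
The bound in Theorem \ref{thm resonance}(1) is attained. If $H=G$ is semisimple of split rank $r$ and $V$ is the Steinberg representation, then $\rho(V)=r$ and $\Ext^r_G(V,\BC)\neq0$.

The equality of multiplicities in Theorem \ref{thm resonance}(4) can fail when $\rho>0$. For $H=G=\SL_2(F)$ and $B$ a Borel subgroup, $\Ind_B^G(\delta_B)$ is distinguished and its contragredient is not. We do not know whether it can fail for irreducible $V$.
\end{rem}

\section{Some symmetric pairs}\label{sec ex}

\subsection{Unimodular pairs}

Let $(G,G^\theta)$ be a unimodular symmetric pair in the sense of \cite[Section 1]{LM}, and let $H$ be the neutral component of $G^\theta$. We keep the assumption on the center. All Galois pairs and all pairs of Prasad--Takloo-Bighash type are unimodular \cite[Section 1]{LM}.

The groups $P_\fc$ and $M_\fc$ are $\theta$-stable, so unimodularity gives $\delta_\fc=\delta_{P_\fc}^{1/2}$ on $L_\fc$. Hence $V$ is resonant along $\fc$ exactly when the trivial character of $S_\fc$ occurs in the \emph{normalized} Jacquet module $r_{P_\fc}(V)$. This condition does not see the sign of the exponents, and so it is compatible with the Aubert involution $V\mapsto\widehat V$ of \cite{Au}.

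\begin{cor}\label{cor aubert}
For a unimodular pair and an irreducible representation $V$, one has $\rho(\widehat V)=\rho(V)$. If $V$ is square-integrable, then:
\begin{enumerate}
\item $\Ext^i_{G^\theta}(\widehat V,\BC)=0$ for all $i>0$;
\item the canonical pairing between $\Hom_{G^\theta}(\widehat V,\BC)$ and $\Hom_{G^\theta}(\widehat V^\vee,\BC)$ is perfect;
\item $\dim\Hom_H(\widehat V,\BC)$ is given by \eqref{eq mult}.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite[Th\'eor\`eme 1.7]{Au}, the class of $r_{P_\fc}(\widehat V)$ in the Grothendieck group is, up to sign, the Aubert dual of that of $r_{P_{-\fc}}(V)$. So the two have the same central exponents. Thus $\widehat V$ is resonant along $\fc$ if and only if $V$ is resonant along $-\fc$.

Let $V$ be square-integrable, let $\lambda$ be a cocharacter in a cone $\fc\neq\{0\}$, and let $\varpi$ be a uniformizer. The element $\lambda(\varpi)$ contracts $N_\fc\neq\{1\}$. By Casselman's criterion \cite[Section 4.4]{Ca}, every central exponent $\chi$ of $r_{P_\fc}(V)$ satisfies $|\chi(\lambda(\varpi))|<1$. So $\rho(\widehat V)=\rho(V)=0$, and we conclude by Theorem \ref{thm resonance} and Remark \ref{rem disconnected}.
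\end{proof}

The representations $\widehat V$ of the corollary are not tempered, unless $V$ is cuspidal.

\subsection{The group case}

Let $G=H\times H$, where $H$ has compact center, and let $V=\pi_1\otimes\pi_2^\vee$ with $\pi_1$ and $\pi_2$ of finite length. The cones in $\fa^+$ correspond to the standard parabolic subgroups $Q$ of $H$. Theorem \ref{thm resonance}(1) says that $\Ext^i_H(\pi_1,\pi_2)=0$ for $i>0$, unless $r_Q(\pi_1)$ and $r_{\overline Q}(\pi_2)$ share a central exponent for some $Q$ of corank at least $i$.

Take $U_y=U^H_y\times U^H_y$, with $U^H$ a level structure for the pair $(H,H)$. The canonical pairing between $\Hom_H(\pi_1,\pi_2)$ and $\Hom_H(\pi_2,\pi_1)$ is then
\[\{f,g\}=\sum_\tau\frac{(-1)^{\dim\tau}}{\vol(H_\tau)}\ \mathrm{trace}\big(gf\mid\pi_1^{U^H_\tau}\big).\]
For $f=g=\mathrm{id}$, this is the value at the identity of the Euler--Poincar\'e function of \cite{SS}.

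\subsection{The Galois pair $(\SL_2(E),\SL_2(F))$}

Let $E/F$ be a quadratic extension, and let $V=I(\chi)$ be the normalized principal series attached to a character $\chi$ of $E^\times$. There is a single nonzero cone in $\fa^+$. The normalized Jacquet module $r(V)$ has constituents $\chi^{\pm1}$. Both $\Ext^0_\partial(V)$ and $\Ext^1_\partial(V)$ have dimension $\beta=\dim\Hom_{F^\times}(r(V),\BC)$.

The multiplicities $m=\dim\Hom_H(V,\BC)$ are known by \cite{AP}, and are listed in \cite[Section 8]{LM}. The sequence \eqref{eq six} completes that list as follows. In the third row, $E'\neq E$ is another quadratic extension.

\begin{center}
\begin{tabular}{l|c|c|c|c}
$\chi$ & $m$ & $\beta$ & $\dim\Ext^1_H(V,\BC)$ & rank of $\{\ ,\ \}$\\ \hline
$\chi_F\circ \mathrm{N}_{E/F}$, $\chi_F^2\neq\mathbf 1$ & 2 & 0 & 0 & 2\\
$\mathbf 1$ & 2 & 1 & 0 & 1\\
$\omega_{E'/F}\circ \mathrm{N}_{E/F}$ & 3 & 2 & 1 & 2\\
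$\chi_{|F^\times}=\mathbf 1$, $\chi^2\neq\mathbf 1$ & 1 & 2 & 1 & 0
\end{tabular}
\end{center}

Each row is stable under passing to the contragredient. The values of $\beta$ hold because $F^\times$ acts on $r(V)$ by a nontrivial Jordan block in the second row, and $r(V)$ is semisimple in the last two. The first row is not resonant. In the second and fourth rows the closed period is nonzero and $\min(m,\beta)=1$, so the radical is a line, and \eqref{eq six} gives the remaining entries. In the third row the Euler--Poincar\'e characteristic is constant under unramified twists of $\chi$ \cite{AS}, so it equals $2$ by the first row. This gives $\Ext^1$, and then the rank.

For $\chi=\mathbf 1$, Lu and Matringe construct a second period by cancelling the poles of two open intertwining periods. The table shows that it spans the quotient of $\Hom_H(V,\BC)$ on which the canonical pairing is nondegenerate.

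\end{document}
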